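\documentclass[12pt]{amsart}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hol}{\mathrm{hol}}

\title{Normal Surfaces and Unknot Detection at a Single Value of the Quantum Parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The colored Jones polynomials of a link depend on a parameter $t$. We show that they satisfy recursions over $\Z[t^{\pm1}]$ whose leading parts are products of binomials. Each binomial comes from a normal surface in the link exterior, and its exponent is bounded by the Euler characteristic of that surface. It follows that the values at any one $t$ that is not a root of unity, in any field, detect the unknot and the unlink. In characteristic zero, all but finitely many colors distinguish a given nontrivial knot from the unknot.
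\end{abstract}
\maketitle

\section{Introduction}
This paper asks how much topology a quantum invariant retains when its parameter is fixed at one value away from the roots of unity. Frohman and Kania-Bartoszynska \cite{FKB} studied the Turaev--Viro sum for such values and found that it is governed by normal surfaces and their Euler characteristics. For cusped manifolds their series is the 3D index \cite{GV,GHHR}. We show that normal surfaces govern the colored Jones polynomials $J_N$ as well, tightly enough to force the existence of spanning disks.

The main result, Theorem \ref{main}, concerns a link $L$ that is not an unlink. It says that the ideal of $\Z[t^{\pm1}]$ generated by the differences $J_N(L)-J_N(\text{unlink})$ contains a product of cyclotomic polynomials. So these differences cannot all vanish at any $t$, in any field, unless $t$ is a root of unity. For instance, the rational numbers $J_N(K)|_{t=2}$ decide whether a knot $K$ is trivial. For a nontrivial knot and a fixed complex $t$ that is not a root of unity, we show that only finitely many colors give the value of the unknot. When $|t|\neq1$, the growth rate of $|J_N|$ already detects the unknot. In particular the colored Jones polynomials detect the unknot, and so do the finite type invariants with values in any one field $\Z/p$.

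These last statements were expected on several grounds. Unknot detection by the colored Jones polynomials would follow from the volume conjecture \cite{MM}, or from the strong slope conjecture \cite{Ga2,KT,Ka}, and Andersen has announced a gauge-theoretic approach in lectures. Khovanov homology is known to detect the unknot \cite{KM}. The Jones polynomial alone does not detect unlinks \cite{EKT}. The preprint \cite{CC} claims that it detects the unknot; we do not use that claim, and it says nothing about a fixed value of $t$.

The terms of the state sum for $J_N$ cancel too much to be estimated one at a time. We study a recursion instead. Recursions exist by \cite{GL}, and the point here is to control their leading parts. Every quantum factorial in the state sum belongs to a tetrahedron of Thurston's octahedral triangulation \cite{CM,We} and satisfies a three-term relation, as in Dimofte's quantization of the gluing equations \cite{Di}. When one term dominates, the relation lowers the order of the sum. When two terms tie in every tetrahedron, we are looking at a normal surface, and the order can be lowered at the cost of a binomial. The binomials are assembled by an argument modeled on Sabbah's construction of Bernstein--Sato relations \cite{Sa}. Our surfaces need not be essential, so we do not prove the slope conjecture. The number of colors we need depends on the link.

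Section \ref{prel} sets up the state sum and the triangulation. Section \ref{fact} treats the quantum factorials. Section \ref{surf} builds the surfaces and computes their Euler characteristics. The last section derives the recursion and the detection results.

\section{Preliminaries}\label{prel}
\subsection{Special Functions}
Let $q=t^4$, and put
\[
\{m\}=q^{m/2}-q^{-m/2},\qquad [m]=\{m\}/\{1\},\qquad \{m\}!=\{1\}\{2\}\cdots\{m\}.
\]
For a real number $y$ let $y^-=\max(-y,0)$. For an oriented link $L$ with $|L|$ components, $J_N=J_N(L)\in\Z[t^{\pm1}]$ is the colored Jones polynomial with every component colored by the $N$-dimensional representation. It is normalized so that the unlink has $J_N=[N]^{|L|}$.

Present $L$ as the closure of a braid on at least two strands, running upward. By inserting the words $\sigma_i^2\sigma_i^{-2}$, arrange that the diagram is connected and that every component has an overpass and an underpass. A \emph{segment} is an edge of the underlying four-valent graph.

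A \emph{state} consists of an integer $n$ and an integer label $i$ on each segment, such that at every crossing the incoming and outgoing labels have the same sum. At a crossing $c$ of sign $\epsilon$, write the labels of the overpass as $a$ (incoming) and $a'$ (outgoing). Write those of the underpass as $n-b$ and $n-b'$. Then
\[
k:=a'-a=b'-b.
\]
We center these numbers by putting $I=i-n/2$, $A=a-n/2$, $A'=a'-n/2$, $B=b-n/2$ and $B'=b'-n/2$.

List the five numbers $a,a',b,b',k$ at all the crossings as a vector $\ell=(\ell_j)_{j\in\cJ}$. Some segment runs from an overpass to an underpass, so $n$ is the sum of two coordinates of $\ell$. The states therefore form a subgroup $\cA\subset\Z^{\cJ}$, and $n$ extends to a linear function on $\Z^\cJ$. Put $\eta_j=1$ for the coordinates $a',b'$ and $\eta_j=-1$ for $a,b,k$. Define a quadratic form and a linear form on $\cA$ by
\[
Q=\sum_c\frac{\epsilon}{4}\big((A+A')(B+B')+n^2\big),\qquad
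P=\sum_c\frac{\epsilon}{4}(k+2n)-\sum_{\mathrm{top}}I .
\]
The last sum is over the strands at the top of the braid. Both forms take values in $\frac14\Z$. We write $Q(v,w)$ for the symmetric bilinear form with $Q(v,v)=Q(v)$. The $R$-matrix formula for the colored Jones polynomial is
\begin{equation}\label{sum}
J_{n+1}=\sum_{\ell}(-1)^{\kappa(\ell)}q^{Q(\ell)+P(\ell)}\prod_j\{\ell_j\}!^{\,\eta_j}.
\end{equation}
The sum is over the states with the given $n$ and all $\ell_j\geq0$, and $\kappa$ is the sum of $k$ over the positive crossings. This is the formula of \cite[Section 2]{Mu}, with $q$ inverted, the picture turned over, and the division by $[N]$ omitted. We set $J_N=0$ for $N\le0$.

\begin{lemma}\label{finite}
Given $n$ and $C\geq 0$, only finitely many states have $a,b,k\geq -C$ at every crossing. If $C=0$, these states have all $\ell_j\geq0$.
\end{lemma}
\proof Follow the link from a segment to the next overpass, where the label is at least $-C$. Each underpass on the way raises the label by at most $C$. This bounds the original label from below. Following the link to the next underpass bounds it from above. The last statement holds because $a'=a+k$ and $b'=b+k$. \qed

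For a rational number $s$ put
\[
J^s_N=q^{-s(N^2-1)/4}J_N,\qquad Q_s=Q-sn^2/4,\qquad P_s=P-sn/2 .
\]
Then (\ref{sum}) holds with $J^s,Q_s,P_s$ in place of $J,Q,P$.

\subsection{Closed Braids and Ideal Triangulations}\label{tri}
Place two \emph{poles} $\infty_+$ and $\infty_-$ in $S^3$, above and below the projection sphere. We use the standard decomposition of $S^3-L$ into one octahedron per crossing, with vertices at the poles and ideal vertices on $L$. It is constructed in \cite[Section 3]{We}, where each octahedron appears as four tetrahedra; see also \cite{CM}.

There is an edge $H_R$ from pole to pole through each region $R$ of the diagram. Each segment has an edge $U$ going up to $\infty_+$ and an edge $D$ going down to $\infty_-$. The two segments of an overpass share their edge $U$, and those of an underpass share their edge $D$. Each segment has a left face and a right face, with edges $H_R$, $U$, $D$, where $R$ is the region on that side.

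The octahedron at a crossing has its top vertex on the overpass and its bottom vertex on the underpass. Its eight faces are the left and right faces of the four half-segments at the crossing. We name these half-segments $a,a',b,b'$, after their labels. The equator consists of the edges $H_{\rm w},H_{\rm s},H_{\rm e},H_{\rm n}$ of the regions to the west, south, east and north. Its vertices alternate between $\infty_+$ and $\infty_-$.

The two faces of $a$ meet along $D_a$, and those of $a'$ meet along $D_{a'}$. The edge $U$ of the overpass occurs twice: as $U^l$ between the two left faces, and as $U^r$ between the two right faces. In the same way, the underpass gives edges $U_b$, $U_{b'}$, $D^l$ and $D^r$. Octahedra are glued along each segment, left face to left face and right face to right face.

Add the diagonal $E_+$ joining the two copies of $\infty_+$ and the diagonal $E_-$ joining the two copies of $\infty_-$. This cuts the octahedron into five tetrahedra, one for each of $a,a',b,b',k$. Their pairs of opposite edges are listed below, with $H_l$ and $H_r$ the edges to the left and right of the half-segment.
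\begin{equation}\label{table}
\begin{array}{c|ccc}
\text{tetrahedron}&\text{angle }0&\text{angle }0&\text{angle }\pi\\ \hline
j=a,a'&H_l,\,U^r&H_r,\,U^l&D_j,\,E_+\\
j=b,b'&H_l,\,D^r&H_r,\,D^l&U_j,\,E_-\\
j=k&H_{\rm w},\,H_{\rm e}&E_+,\,E_-&H_{\rm s},\,H_{\rm n}
\end{array}
\end{equation}

The table also assigns dihedral angles. Let $H_0$ and $H_1$ be the edges through the regions to the left and to the right of the whole braid. These two edges have total angle $0$. Every other edge has total angle $2\pi$:
\begin{itemize}
\item $E_\pm$ gets $\pi$ from two tetrahedra of its octahedron;
\item $U$ gets $\pi$ from the underpass at each end of its overarc, and $D$ likewise from two overpasses;
\item $H_R$ gets $\pi$ from the crossings at the bottom and top of $R$.
\end{itemize}

We use the description of normal surfaces by edge weights from \cite{FKB}. Given six even integers on the edges of a tetrahedron, let $C_1\geq C_2\geq C_3$ be the sums over the pairs of opposite edges. If $C_1=C_2$, the weights are those of $(C_1-C_3)/2$ parallel quads together with an integer combination of the four triangles. The quads miss the pair with sum $C_3$.

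\section{Quantum Factorial Details}\label{fact}
\subsection{The three-term relation}
To make sense of factorials of negative integers we introduce a variable $u$, which is set to $1$ at the end. If $\eta_j=1$, define $\phi_j:\Z\to\mathbb{Q}(t,u)$ by
\[
\phi_j(0)=1,\qquad \phi_j(m)=(uq^{m/2}-u^{-1}q^{-m/2})\,\phi_j(m-1).
\]
If $\eta_j=-1$, let $\phi_j(m)=1/\{m\}!$ for $m\geq0$ and $\phi_j(m)=0$ for $m<0$. Put $\Phi(\ell)=\prod_j\phi_j(\ell_j)$.

Let $\Lambda=\frac14\Z^\cJ\oplus\Z^\cJ$. An element $(\alpha,v)\in\Lambda$ is the \emph{exponent} of the \emph{monomial} operator
\[
(X^\alpha Y^vf)(\ell)=q^{\alpha\cdot\ell}f(\ell+v).
\]
Monomials commute up to powers of $t$. They span a ring $\cT$ over $\mathbf{k}=\Z[t^{\pm1},u^{\pm1}]$. For each $j$,
\begin{equation}\label{three}
Y_j^{\eta_j}\Phi=\big(c_jX_j^{1/2}-c_j^{-1}X_j^{-1/2}\big)\Phi,
\end{equation}
where $c_j=uq^{1/2}$ if $\eta_j=1$ and $c_j=1$ if $\eta_j=-1$.

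A \emph{direction} is a pair $\omega=(w,p)\in\mathbb{R}^\cJ\oplus\mathbb{R}^\cJ$. It gives a monomial, and any unit multiple of it, the weight $\omega(X^\alpha Y^v)=\alpha\cdot w+v\cdot p$. Write $y_j=\eta_jp_j$. The three terms of (\ref{three}) have weights $y_j$, $w_j/2$ and $-w_j/2$.

\begin{definition}
A direction is {\bf admissible} if for every $j$ the largest of these three weights occurs at least twice. That is, either $y_j=|w_j|/2$, or $w_j=0$ and $y_j\leq0$. A {\bf chamber} is the closed cone of directions obtained by prescribing, for every $j$, the order of the three weights.
\end{definition}

Fix a chamber, and divide (\ref{three}) on the left by its heaviest term. The result is
\begin{equation}\label{contract}
\Phi=(Z_j'+Z_j'')\Phi,
\end{equation}
where $Z_j',Z_j''$ are unit multiples of monomials and $\omega(Z_j'')\leq\omega(Z_j')\leq0$ throughout the chamber. A direction in the chamber is admissible exactly when $\omega(Z_j')=0$ for all $j$.

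\begin{prop}\label{lead}
Let $\omega$ be a sufficiently divisible integer multiple of a rational admissible direction, and put $\Theta_\omega=X^{-p}Y^w$.
\begin{itemize}
\item[{\bf(i)}] $\Theta_\omega Z=q^{\omega(Z)}Z\,\Theta_\omega$ for every monomial $Z$.
\item[{\bf(ii)}] There is a unit $\rho_\omega\in\mathbf{k}$ with the following property. For any chamber containing $\omega$, the function $(\Theta_\omega-\rho_\omega)\Phi$ is a $\mathbf{k}$-combination of functions $Z\Phi$, where $\omega(Z)<0$ and $\omega'(Z)\leq0$ for every admissible $\omega'$ in the chamber.
\item[{\bf(iii)}] At $u=1$ we have $\rho_\omega=\pm q^{\frac12\sum_j(p_jw_j+p_j-y_j^-)}$.
\end{itemize}
\end{prop}

\proof Part {\bf(i)} is the commutation rule for monomials. For the rest, write $\Theta_\omega=\prod_j\Theta_j$, where $\Theta_j=X_j^{-p_j}Y_j^{w_j}$ involves only the $j$th variable. If $(w_j,p_j)=0$ then $\Theta_j=1$.

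Otherwise $\omega(Z_j'')<0$. The exponents of $\Theta_j$ and $Z_j'$ both lie on the line in the $j$th plane where $\omega$ vanishes. By divisibility, $\Theta_j=\rho_j(Z_j')^{e}$ for an integer $e$ and a unit $\rho_j$. A change of chamber at most inverts $Z_j'$, so $\rho_j$ does not depend on the chamber.

By (\ref{contract}), $Z_j'\Phi=\Phi-Z_j''\Phi$ and $(Z_j')^{-1}\Phi=\Phi+(Z_j')^{-1}Z_j''\Phi$. Hence $(Z_j')^e\Phi-\Phi$ is a combination of functions $Z\Phi$, where $Z$ is a product of powers of $(Z_j')^{\pm1}$ and a positive power of $Z_j''$. Multiplying over $j$ gives {\bf(ii)}, with $\rho_\omega=\prod\rho_j$.

To find $\rho_j$ at $u=1$, apply $\Theta_j$ to a nonzero function $\psi$ of one variable with $Z_j'\psi=\psi$.
\begin{itemize}
\item If $w_j>0$, take $\psi(m)=q^{\eta_jm(m+1)/4}$.
\item If $w_j<0$, take $\psi(m)=(-1)^mq^{-\eta_jm(m+1)/4}$.
\item If $w_j=0$, take $\psi$ supported at $m=-(1+\eta_j)/2$.
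\end{itemize}
In the first two cases $\rho_j=\pm q^{\eta_j|w_j|(w_j+1)/4}$ and $p_j=\eta_j|w_j|/2$. In the third, $\rho_j=q^{p_j(1+\eta_j)/2}$. All three agree with {\bf(iii)}. \qed

\subsection{A finiteness lemma}
Let $\Lambda_0\subset\Lambda$ be a subgroup, and let $M$ be a monomial whose exponent has infinite order modulo $\Lambda_0$. Let $\cT_0\subset\cT$ be the subring generated by $M^{-1}$ and the monomials with exponent in $\Lambda_0$. It is obtained from $\mathbf{k}$ by skew polynomial and skew Laurent extensions, so it is left Noetherian. Put
\[
W=\{\omega:\ \omega\text{ vanishes on }\Lambda_0,\ \ \omega(M)\geq0\}.
\]
For a cone $\sigma\subset W$, let $\cT_\sigma$ be the span of the monomials whose weight is nonpositive on all of $\sigma$.

\begin{lemma}\label{serre}
If $W$ is a finite union of rational polyhedral cones $\sigma$, then $\bigcap_\sigma\cT_\sigma\Phi$ is a finitely generated $\cT_0$-module.
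\end{lemma}

\proof By Gordan's lemma there is a finite set $\Omega\subset\Lambda$ that contains generators for the monoid of exponents of each $\cT_\sigma$. For $\Delta\subset\Omega$, let $\Gamma_\Delta$ be the monoid generated by the exponents of $\cT_0$, by $\Omega\setminus\Delta$, and by $-\Delta$. Let $\cT_\Delta$ be the span of the corresponding monomials.

We claim that each $\cT_\Delta$ contains some $\cT_\sigma$. Choose $\omega$ in the relative interior of the cone of directions that are nonpositive on $\Gamma_\Delta$. Then $\omega\in W$. Suppose $\lambda\in\Omega$ and $\omega(\lambda)\leq0$. One of $\pm\lambda$ lies in $\Gamma_\Delta$, and if $\omega(\lambda)<0$ it must be $\lambda$. If $\omega(\lambda)=0$, then the whole cone vanishes on $\lambda$. So $\Gamma_\Delta$ contains a positive multiple of each of $\pm\lambda$, and hence contains both. Thus $\cT_\sigma\subset\cT_\Delta$ for any $\sigma$ containing $\omega$.

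It now suffices to show that $\bigcap_\Delta\cT_\Delta\Phi$ is finitely generated. We use Serre's argument for projective space. Let $Z_\Delta$ be the monomial with exponent $\sum_{\lambda\in\Delta}\lambda$. Let $\mathcal{P}$ be the skew polynomial ring over $\cT_0$ in variables $T_\Delta$ of degree one, which commute with $\cT_0$ and with each other as the $Z_\Delta$ do. This ring is left Noetherian. It acts on $(\cT\Phi)[T^{\pm1}]$, with $T_\Delta$ acting as the invertible operator $Z_\Delta T$.

Put $\mathcal{N}=\mathcal{P}\Phi$. The degree zero part of the localization $\mathcal{N}[T_\Delta^{-1}]$ is $\cT_\Delta\Phi$. So the intersection is the degree zero part of $H^0$ of the \v{C}ech complex of $\mathcal{N}$, formed by inverting nonempty sets of the variables $T_\Delta$.

For every finitely generated graded $\mathcal{P}$-module, each graded part of each \v{C}ech group $H^i$ is finitely generated over $\cT_0$. For a free module this is the usual computation, because the complex splits according to monomials in the $T_\Delta$ exactly as in the commutative case. A general module $\mathcal{N}$ fits in an exact sequence $0\to\mathcal{N}'\to\mathcal{F}\to\mathcal{N}\to0$ of finitely generated graded modules with $\mathcal{F}$ free. Localization is exact, so $H^i(\mathcal{F})\to H^i(\mathcal{N})\to H^{i+1}(\mathcal{N}')$ is exact. The complex has bounded length, and descending induction on $i$ finishes the proof. \qed

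\section{Normal Surfaces}\label{surf}
\subsection{The surface of a direction}
Fix a rational number $s$.

\begin{definition}
A direction $(w,p)$ is {\bf balanced} if $w\in\cA\otimes\mathbb{R}$ and
\begin{equation}\label{bal}
2Q_s(v,w)+p\cdot v=0\qquad\text{for all }v\in\cA .
\end{equation}
Write $\delta=n(w)$, and let $W$ be the set of balanced directions with $\delta\geq0$. A {\bf sector} is the intersection of $W$ with a chamber. A direction is {\bf extreme} if it is admissible, has $\delta>0$, and spans an extremal ray of a sector.
\end{definition}

The sectors are finitely many pointed rational polyhedral cones, so there are finitely many extreme rays. In this section the letters $a,A,k,I,\dots$ refer to the real state $w$, and we write $A_v,k_v,\dots$ for another state $v$.

Let $\mathrm{wr}$ be the writhe of the diagram. Apply (\ref{bal}) to the state $v_0$ with $n=2$ and all labels equal to $1$. Its centered labels vanish, so
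\begin{equation}\label{slope}
(s-\mathrm{wr})\,\delta=\sum_c(y_{a'}+y_{b'}-y_a-y_b).
\end{equation}

\begin{prop}\label{build}
A sufficiently divisible integer multiple $\omega$ of a rational extreme direction determines an embedded spun normal surface in $S^3-L$. It is the interior of a compact surface $F$ in the exterior of $L$, with these properties.
\begin{itemize}
\item[{\bf(i)}] On each boundary torus, $\partial F$ consists of parallel essential curves that meet the meridian $\delta$ times in all.
\item[{\bf(ii)}] The boundary slopes add up to $s-2\,\mathrm{lk}(L)$, where $\mathrm{lk}(L)$ is the sum of the pairwise linking numbers.
\item[{\bf(iii)}] $F$ has no closed components.
\end{itemize}
\end{prop}

\proof {\bf Edge weights.} Since labels are conserved at crossings, there are numbers $h_R$, one for each region, with
\[
h_l-h_r=2I
\]
across every segment. They will be the weights of the edges $H_R$. For a half-segment $j$ let $\bar h_j=(h_l+h_r)/2$, and let $\bar h$ be the mean of the four weights at the crossing. Checking the two signs of crossing gives
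\begin{gather}
h_{\rm s}+h_{\rm n}=2\bar h+\epsilon k,\qquad h_{\rm w}+h_{\rm e}=2\bar h-\epsilon k,\label{h1}\\
\bar h_{a'}-\bar h=\bar h-\bar h_a=\tfrac{\epsilon}{2}(B+B'),\qquad
\bar h_{b'}-\bar h=\bar h-\bar h_b=\tfrac{\epsilon}{2}(A+A').\label{h2}
\end{gather}

We denote the remaining weights by the names of their edges. At each crossing choose $E_+$ and $E_-$ with $E_++E_-=2\bar h+2y_k$, and put
\[
z_j=E_+-\bar h_j-2y_j\quad(j=a,a'),\qquad z_j=\bar h_j+2y_j-E_-\quad(j=b,b').
\]
Let $v$ be a state with $n(v)=0$. Substituting (\ref{h2}), and using $A_v'-A_v=B_v'-B_v=k_v$, we get
\begin{align}
A_vz_a&-B_vz_b-A_v'z_{a'}+B_v'z_{b'}\label{key}\\
&=\tfrac{\epsilon}{2}\big((A_v+A_v')(B+B')+(B_v+B_v')(A+A')\big)\notag\\
&\quad+2\big(A_v'y_{a'}+B_v'y_{b'}-A_vy_a-B_vy_b-k_vy_k\big).\notag
\end{align}
Summed over the crossings, the right side is $2(2Q_s(v,w)+p\cdot v)$, which is zero. The left side sums to
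\[
\sum_{\text{segments}}I_v\cdot(z\text{ at the head}-z\text{ at the tail}).
\]
The states with $n=0$ are exactly the $1$-cycles of the graph. So the differences of $z$ along segments form a coboundary. Raising $E_+$ and lowering $E_-$ at a crossing raises its four numbers $z_j$ equally. We may therefore choose the $E_\pm$ so that $z$ has the same value at both ends of every segment.

Now choose numbers $U$ and $D$ in each octahedron, and set
\begin{gather*}
U^l=U-\delta/2,\qquad U^r=U+\delta/2,\qquad D_j=U-z_j\quad(j=a,a'),\\
D^l=D+\delta/2,\qquad D^r=D-\delta/2,\qquad U_j=D+z_j\quad(j=b,b').
\end{gather*}
By divisibility all these weights can be taken to be even integers. By (\ref{table}) and (\ref{h1}), the three sums of opposite weights in the $j$th tetrahedron are
\begin{equation}\label{cols}
w_j,\quad -w_j,\quad 2y_j
\end{equation}
up to order and a common additive constant. Admissibility says that $C_1=C_2$. So each tetrahedron receives quads of at most one type, and an integer combination of triangles.

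{\bf The surface.} On the left face of a segment, the weight of the upward edge minus that of the downward edge is $z-\delta/2$. On the right face it is $z+\delta/2$. This holds in the octahedra at both ends of the segment. The number of normal arcs around either pole of a face depends only on this difference and on $h_R$, so these numbers match under the gluing.

Add enough copies of the two spheres linking the poles to make all numbers of triangles at the poles nonnegative. At every ideal vertex of every tetrahedron, put an infinite sequence of triangles. Every edge has an end at a pole, so we can number the intersection points along each edge from a pole. The disks then fit together into an embedded surface. Discard the components that are spheres linking a pole. These operations change all the $h_R$ by one constant, and from now on $h_R$ is the actual weight of $H_R$.

Consider a cusp torus. Follow a triangle that is far out in the cusp around a loop $\gamma$ in this torus. It returns displaced by some number of places $\hol(\gamma)$, and $\hol$ is a homomorphism on the first homology of the torus. As for any spun normal surface \cite{Ti}, the triangles far out form one end of the infinite cyclic cover defined by $\hol$. If $\hol\neq0$, this end is a union of annuli. Cutting them off leaves boundary curves that lie in the kernel of $\hol$ and meet $\gamma$ in $|\hol(\gamma)|$ points.

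Measure the displacement on the upward edges. The loop that goes from $U^l$ under the strand to $U^r$ is the negative meridian $-\mu$, so $\hol(\mu)=-\delta$. This proves {\bf(i)}.

The blackboard longitude $\lambda$ passes through the left faces. Along it, the position on the upward edge is unchanged at an overpass, and it changes by $U_{b'}-U_b=z_{b'}-z_b$ at an underpass. Both $z$ and $\bar h_j$ are functions on segments, so their increments along the link add up to zero. Summing over the components of $L$ gives
\begin{align}
\sum\hol(\lambda)&=\sum_c(z_{b'}-z_b)=\tfrac12\sum_c(z_{b'}-z_b+z_a-z_{a'})\label{long}\\
&=\sum_c(y_{a'}+y_{b'}-y_a-y_b).\notag
\end{align}
The slope on a component is $\hol(\lambda)/\delta$ plus the writhe of that component. So (\ref{slope}) gives {\bf(ii)}.

{\bf Closed components.} Suppose $F_0$ is a closed component. It is not a vertex link, so it contains a quad. It has finite weights on all edges. Define a direction $\omega_0$ from these weights by reversing the formulas above, with $\delta=0$.

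For $F_0$ the numbers $z=U-D$ agree at the two ends of each segment. So (\ref{key}) gives (\ref{bal}) for all $v$ with $n(v)=0$. The sum (\ref{long}) vanishes because $F_0$ is closed, and this gives (\ref{bal}) for $v_0$. Hence $\omega_0\in W$.

By (\ref{cols}), the $j$th component of a direction is determined linearly by the quads in the $j$th tetrahedron. The quads of $F_0$ are among those of $F$. So for each $j$, the $j$th component of $\omega_0$ is a multiple of that of $\omega$ by a number in $[0,1]$. Then $\omega_0$ and $\omega-\omega_0$ lie in every sector that contains $\omega$. Since $\omega_0$ is nonzero and has $\delta=0$, this contradicts the extremality of $\omega$. \qed

\subsection{The contribution of a surface}
For $\omega$ as in Proposition \ref{build}, put
\[
\beta(\omega)=2P_s(w)+\sum_j(p_j-y_j^-).
\]
This number will be an exponent in the recursion. Let $h_0,h_1\geq0$ be the weights of $F$ on $H_0$ and $H_1$.

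\begin{prop}\label{euler}
$\beta(\omega)=\chi(F)-2h_0$. In particular $\beta(\omega)\leq\chi(F)$.
\end{prop}

\proof Let $\nu$ be the number of quads of $F$ that miss the edges of angle $\pi$ in their tetrahedron. By (\ref{table}), (\ref{h1}) and (\ref{cols}),
\[
\nu=\sum_c\big((\epsilon k)^-+y_a^-+y_{a'}^-+y_b^-+y_{b'}^-\big).
\]
We compute both sides in terms of $\nu$.

First, $2P_s(w)=\sum_c\epsilon k/2+(\mathrm{wr}-s)\delta-2\sum_{\rm top}I$, and $2\sum_{\rm top}I=h_0-h_1$. By (\ref{slope}), the term $(\mathrm{wr}-s)\delta$ cancels the $p_j$ for $j=a,a',b,b'$. At each crossing, admissibility gives
\[
\epsilon k/2+p_k-y_k^-=-(\epsilon k)^-,
\]
both when $k\neq0$ and when $k=0$. Therefore $\beta(\omega)=h_1-h_0-\nu$.

Next, realize $F$ as a finite union of normal disks, cut off along edge paths far out in the cusps. Give each corner of each disk the dihedral angle from (\ref{table}), and apply the combinatorial Gauss--Bonnet formula. A triangle contributes $0$ to $\chi(F)$, and so does a quad that meets the edges of angle $\pi$. Each of the other $\nu$ quads contributes $-1$. An interior vertex contributes $1$ if it lies on $H_0$ or $H_1$, and $0$ otherwise.

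It remains to see that the boundary contributes nothing. On a cusp torus, the triangles have angle sum $\pi$ and the vertices have angle sum $2\pi$. So the total turning of a boundary curve of $F$ is, up to sign, the value on its class of the angular holonomy, which is a homomorphism from the first homology of the torus to $\mathbb{R}$; see \cite{FG}. We check that it vanishes on two generators.

The two faces of a segment cut the torus in a meridian, with one vertex on $U$ and one on $D$. The angle on the forward side of this meridian is $\pi$ at each vertex, coming from the next underpass and the next overpass respectively. So the meridian does not turn. The longitude through the left faces turns only around edges $U^l$ and $D^l$, where all angles are $0$. So it does not turn either.

We conclude that $\chi(F)=h_0+h_1-\nu$, which proves the formula. \qed

\section{The Invariant Sums}
Fix a rational number $s$ and a positive integer $d$. Let $\Lambda_0\subset\Lambda$ consist of the exponents $(\alpha,v)$ such that
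\[
v\in\cA,\qquad d\mid n(v),\qquad \alpha\cdot\ell=2Q_s(v,\ell)\ \text{ for all }\ell\in\cA .
\]
Monomials with exponents in $\Lambda_0$ commute, because $Q_s$ is symmetric. Let $M$ be multiplication by $q^{n(\ell)}$, so that $\omega(M)=\delta$. The directions that vanish on $\Lambda_0$ are exactly the balanced ones. Thus the two uses of the letter $W$ agree.

On each extreme ray choose one direction $\omega$, divisible enough that Propositions \ref{lead} and \ref{build} apply, that all weights $\omega(Z)$ are integers, and that the exponent of $\Theta_\omega$ lies in $\Lambda_0$. The last condition can be met by (\ref{bal}). Taking the product over the chosen directions, put
\[
\mathcal{B}_m=\prod_\omega\ \prod_{r=0}^{m-1}\big(\Theta_\omega-q^{-r}\rho_\omega\big).
\]

\begin{prop}\label{relation}
For some $m$ we have $\mathcal{B}_m\Phi\in M^{-1}\cT_0\Phi$.
\end{prop}

\proof Let $e\geq0$. We first show that for all large $m$ and every sector $\sigma$,
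\begin{equation}\label{chart}
M^e\mathcal{B}_m\Phi\in\cT_\sigma\Phi .
\end{equation}

Let $\omega_1,\dots,\omega_g$ span the admissible extremal rays of $\sigma$, using the chosen directions on those with $\delta>0$. Let $V(r_1,\dots,r_g)$ be the span of the functions $Z\Phi$ with $\omega_i(Z)\leq-r_i$ for all $i$. Every $\Theta_\omega$ has weight zero on $W$, so it preserves each of these spaces.

Suppose $\omega_i$ has $\delta>0$ and $\omega_i(Z)=-r$. By Proposition \ref{lead}{\bf(i)},
\[
(\Theta_{\omega_i}-q^{-r}\rho_{\omega_i})Z\Phi=q^{-r}Z\,(\Theta_{\omega_i}-\rho_{\omega_i})\Phi .
\]
By Proposition \ref{lead}{\bf(ii)}, the right side has lower $\omega_i$-weight than $Z\Phi$, and none of the other $g-1$ weights has increased. So this factor maps $V(\dots,r,\dots)$ into $V(\dots,r+1,\dots)$.

Start with $\Phi\in V(0,\dots,0)$ and apply the commuting factors of $\mathcal{B}_m$. We find that $\mathcal{B}_m\Phi$ is a combination of functions $Z\Phi$ with $\omega_i(Z)\leq-m$ when $\omega_i$ has $\delta>0$, and with $\omega_i(Z)\leq0$ otherwise. For large $m$, this gives $\omega_i(M^eZ)\leq0$ for all $i$.

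Now let $\omega'$ span an extremal ray of $\sigma$ that is not admissible. For some $j$, both $Z_j'$ and $Z_j''$ have negative $\omega'$-weight. By (\ref{contract}) we may replace each $Z\Phi$ by $Z(Z_j'+Z_j'')^{r}\Phi$. For large $r$ this makes the $\omega'$-weights as negative as we like, and it raises no weight on $\sigma$. Doing so for each such ray proves (\ref{chart}).

By Lemma \ref{serre}, $\mathcal{N}_0=\bigcap_\sigma\cT_\sigma\Phi$ is a Noetherian $\cT_0$-module. Its submodules $\mathcal{N}_0\cap M^e\cT_0\Phi$ increase with $e$, so they are constant for $e\geq e_0$. Take $e=e_0+1$ in (\ref{chart}). Since $\mathcal{B}_m\in\cT_0$,
\[
M^{e_0+1}\mathcal{B}_m\Phi\in\mathcal{N}_0\cap M^{e_0+1}\cT_0\Phi\subset M^{e_0}\cT_0\Phi .
\]
Divide by $M^{e_0+1}$. \qed

Let $S$ be the shift on sequences, $(Sf)_N=f_{N+1}$.

\begin{theorem}\label{rec}
For every link $L$, rational number $s$ and positive integer $d$, there is a recursion
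\begin{equation}\label{recursion}
\prod_{i}\big(S^{\delta_i}\pm q^{\gamma_i/2}\big)\,J^s=q^{-N}\,\mathcal{C}J^s
\end{equation}
with the following properties.
\begin{itemize}
\item[{\bf(i)}] The product is finite and possibly empty, and each $\delta_i$ is a positive multiple of $d$.
\item[{\bf(ii)}] For each $i$ there is an embedded surface $F_i$ in the exterior of $L$, with no closed components, such that $\gamma_i\leq\chi(F_i)$. Its boundary consists of essential curves that meet each meridian $\delta_i$ times, and its slopes add up to $s-2\,\mathrm{lk}(L)$.
\item[{\bf(iii)}] $\mathcal{C}$ is a finite sum of operators $\pm q^{x}q^{-rN}S^{de}$, with $x\in\mathbb{Q}$, $r\geq0$ and $r,e\in\Z$.
\item[{\bf(iv)}] If $s=0$, then all the $q^x$ and $q^{\gamma_i/2}$ are integer powers of $t$.
\end{itemize}
\end{theorem}

\proof For $f\in\cT\Phi$ put
\[
\langle f\rangle_{N}=\sum_{\ell\in\cA,\ n(\ell)=N-1}(-1)^{\kappa(\ell)}q^{Q_s(\ell)+P_s(\ell)}f(\ell).
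\]
The sum is finite by Lemma \ref{finite}, because $\phi_j$ vanishes at negative integers when $\eta_j=-1$. By the same lemma, $\langle\Phi\rangle_N$ is a Laurent polynomial in $u$ whose value at $u=1$ is $J^s_N$.

Clearly $\langle Mf\rangle=q^{N-1}\langle f\rangle$. For $(\alpha,v)\in\Lambda_0$, the substitution $\ell\mapsto\ell-v$ gives
\[
\langle X^\alpha Y^vf\rangle=\pm q^{-Q_s(v)-P_s(v)}\,S^{n(v)}\langle f\rangle .
\]
Apply $\langle\ \rangle$ to Proposition \ref{relation} and set $u=1$. Up to a signed power of $q$, the factor $\Theta_\omega-q^{-r}\rho_\omega$ becomes
\[
S^\delta\pm q^{\,Q_s(w)+P_s(w)+\frac12\sum_j(p_jw_j+p_j-y_j^-)-r}.
\]
Equation (\ref{bal}) with $v=w$ says that $Q_s(w)+\frac12p\cdot w=0$. So the exponent is $\gamma/2$ with $\gamma=\beta(\omega)-2r$. Propositions \ref{build} and \ref{euler} give {\bf(ii)}. Part {\bf(iv)} holds because $Q$ and $P$ take values in $\frac14\Z$. \qed

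\begin{theorem}\label{main}
\begin{itemize}
\item[{\bf(i)}] Let $L$ be a link that is not an unlink, and let $d\geq1$. There are an integer $m$ and a product $\Pi$ of binomials $1\pm t^e$, with $e>0$, such that for every $N_0\geq1$ the ideal of $\Z[t^{\pm1}]$ generated by
\[
J_N(L)-[N]^{|L|},\qquad N=N_0,\ N_0+d,\ \dots,\ N_0+md,
\]
contains $\Pi$. Hence these differences do not all vanish at any nonzero element $t$ of any field, provided the multiplicative order of $t$ is infinite or exceeds a bound depending only on $L$ and $d$.
\item[{\bf(ii)}] Let $K$ be a nontrivial knot, and let $t\neq0$ be an element of a field of characteristic zero that is not a root of unity. Then $J_N(K)$ and $[N]$ have the same value at $t$ for only finitely many $N\geq1$.
\item[{\bf(iii)}] Let $K$ be a nontrivial knot, and let $t\neq0$ be an element of a field with an absolute value, with $|t|\neq1$. Then $\limsup_N|J_N(K)|^{1/N}$ is either infinite or at most $1$. For the unknot it equals $\max(|t|^2,|t|^{-2})$.
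\end{itemize}
\end{theorem}

\proof We use Theorem \ref{rec} with $s=0$ throughout.

\begin{itemize}
\item[{\bf(i)}] The surface $F_i$ has no closed components, and it has at most $|L|\delta_i$ boundary curves. So $\chi(F_i)\leq|L|\delta_i$. Equality would make $F_i$ a union of disks, with boundary on every boundary torus and each meeting a meridian once. The components of $L$ would then bound disjoint disks. Since $L$ is not an unlink,
\begin{equation}\label{strict}
\gamma_i<|L|\,\delta_i\qquad\text{for all }i .
\end{equation}

Let $\mathcal{D}$ be the difference of the operators on the two sides of (\ref{recursion}), so that $\mathcal{D}J=0$. Write $x=t^{2N}$. Then $\{1\}^{|L|}[N]^{|L|}=(x-x^{-1})^{|L|}$. The shift $S$ replaces $x$ by $q^{1/2}x$, and $q^{-N}=x^{-2}$. So $\mathcal{D}$ takes this sequence to $R(x)$, where $R$ is a fixed Laurent polynomial with coefficients in $\Z[t^{\pm1}]$. The right side of (\ref{recursion}) contributes only powers of $x$ below $x^{|L|}$. The coefficient of $x^{|L|}$ in $R$ is therefore
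\[
\Pi_0=\prod_i\big(q^{|L|\delta_i/2}\pm q^{\gamma_i/2}\big).
\]
By (\ref{strict}), this is a unit times a product of binomials $1\pm t^e$ with $e>0$.

Suppose $\mathcal{D}$ involves only the shifts $S^{de}$ with $|e|\leq m_0$, and that the exponents of $R$ lie among $m_1+1$ consecutive integers. Put $m=2m_0+m_1$, and let $\mathfrak{a}$ be the ideal in the statement. Since $\mathcal{D}J=0$, we have $R(t^{2N})\in\mathfrak{a}$ for the $m_1+1$ values
\[
N=N_0+(m_0+e)d,\qquad 0\leq e\leq m_1 .
\]
These are linear equations modulo $\mathfrak{a}$ for the coefficients of $R$. Their determinant is a unit times the Vandermonde product
\[
\Pi_1=\prod_{0\leq e<e'\leq m_1}\big(1-t^{2d(e'-e)}\big).
\]
By Cramer's rule $\Pi_0\Pi_1\in\mathfrak{a}$. The last statement follows because a root of $1\pm t^e$ has order at most $2e$.

\item[{\bf(ii)}] We use the $p$-adic method of Skolem, Mahler and Lech. Habiro's cyclotomic expansion \cite{Ha} says that there are $C_m\in\Z[q^{\pm1}]$, depending only on $K$, such that for all $N\geq1$,
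\begin{equation}\label{habiro}
\frac{J_N(K)}{[N]}=\sum_{m\geq0}C_m\prod_{e=1}^m\big(q^N+q^{-N}-q^e-q^{-e}\big).
\end{equation}
By Cassels' embedding theorem \cite{Ca}, there is an odd prime $p$ and an embedding of $\mathbb{Q}(t)$ in $\mathbb{Q}_p$ under which $t$ is a unit. Put $d=p-1$, fix $N_0$ with $1\leq N_0\leq d$, and write $N=N_0+d\xi$.

Let $\Z_p\langle\xi\rangle$ be the ring of power series over $\Z_p$ whose coefficients tend to zero. Since $q^d\equiv1\pmod p$, the functions $q^{\pm N}$ belong to $\Z_p\langle\xi\rangle$ and are congruent there to $q^{\pm N_0}$ modulo $p$. The $e$th factor in (\ref{habiro}) is thus divisible by $p$ whenever $e\equiv N_0\pmod d$. So the series converges in $\Z_p\langle\xi\rangle$.

By Strassmann's theorem, its sum either takes the value $1$ only finitely often on $\Z_p$ or is identically $1$. In the second case $J_N(K)=[N]$ at $t$ for all positive $N\equiv N_0\pmod d$, contrary to {\bf(i)}. As $[N]\neq0$ at $t$, each of the $d$ residue classes contains only finitely many $N$ with $J_N(K)=[N]$.

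\item[{\bf(iii)}] Passing to the mirror image inverts $t$, so assume $|q|>1$. A nontrivial knot exterior contains no disk with essential boundary. Hence $\gamma_i\leq\chi(F_i)\leq0$, and $|q^{\gamma_i/2}|\leq1$.

Call $\limsup_N|f_N|^{1/N}$ the rate of a sequence $f$. If $f_{N+\delta}=cf_N+g_N$ with $|c|\leq1$, then the rate of $f$ is at most the larger of $1$ and the rate of $g$. Suppose $J$ has finite rate $\varrho$. The right side of (\ref{recursion}) has rate at most $\varrho/|q|$. Removing the factors on the left one at a time gives $\varrho\leq\max(1,\varrho/|q|)$. Therefore $\varrho\leq1$. \qed
\end{itemize}

\begin{remark}
The coefficients of the expansion of $J_N$ in powers of $t-1$ are integer-valued invariants of finite type. Apply Theorem \ref{main}{\bf(i)} over the field of rational functions in $t$ with coefficients in $\Z/p$. It shows that, for any one prime $p$, the finite type invariants with values in $\Z/p$ detect the unlink.
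\end{remark}

\begin{remark}
The other values of $s$ control the degree in $q$. By \cite{Ga1}, for a knot $K$ there is a $d$ such that $\deg J_N(K)=sN^2/4+bN+\mathrm{const}$ for large $N$ in each residue class modulo $d$, with $s$ and $b$ rational. On such a class, the right side of (\ref{recursion}) has degree at most $(b-1)N+\mathrm{const}$. A factor on the left preserves the linear coefficient $b$ unless $\gamma_i=2b\delta_i$. So some $F_i$ has boundary slope $s$ and $\chi(F_i)/\delta_i\geq2b$. The conjecture of \cite{KT} asks for more, namely an essential surface and an equality.
\end{remark}

\begin{thebibliography}{GHHR}
\bibitem[CC]{CC} A. Carmi and E. Cohen, \emph{On trivial Jones--Vassiliev polynomials}, arXiv:2606.22410.
\bibitem[Ca]{Ca} J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. 14 (1976).
\bibitem[CM]{CM} J. Cho and J. Murakami, \emph{Optimistic limits of the colored Jones polynomials}, arXiv:1009.3137.
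\bibitem[Di]{Di} T. Dimofte, \emph{Quantum Riemann surfaces in Chern--Simons theory}, Adv. Theor. Math. Phys. 17 (2013).
\bibitem[EKT]{EKT} S. Eliahou, L. H. Kauffman and M. B. Thistlethwaite, \emph{Infinite families of links with trivial Jones polynomial}, Topology 42 (2003).
\bibitem[FKB]{FKB} C. Frohman and J. Kania-Bartoszynska, \emph{The quantum content of the normal surfaces in a three-manifold}, J. Knot Theory Ramifications 17 (2008).
\bibitem[FG]{FG} D. Futer and F. Gu\'eritaud, \emph{From angled triangulations to hyperbolic structures}, Contemp. Math. 541 (2011).
\bibitem[Ga1]{Ga1} S. Garoufalidis, \emph{The degree of a $q$-holonomic sequence is a quadratic quasi-polynomial}, arXiv:1005.4580.
\bibitem[Ga2]{Ga2} S. Garoufalidis, \emph{The Jones slopes of a knot}, Quantum Topol. 2 (2011).
\bibitem[GHHR]{GHHR} S. Garoufalidis, C. Hodgson, N. Hoffman and J. H. Rubinstein, \emph{The 3D-index and normal surfaces}, Illinois J. Math. 60 (2016).
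\bibitem[GL]{GL} S. Garoufalidis and T. T. Q. L\^e, \emph{The colored Jones function is $q$-holonomic}, Geom. Topol. 9 (2005).
\bibitem[GV]{GV} S. Garoufalidis and R. van der Veen, \emph{The FKB invariant is the 3d index}, arXiv:2003.00283.
\bibitem[Ha]{Ha} K. Habiro, \emph{A unified Witten--Reshetikhin--Turaev invariant for integral homology spheres}, Invent. Math. 171 (2008).
\bibitem[Ka]{Ka} E. Kalfagianni, \emph{The strong slope conjecture and torus knots}, J. Math. Soc. Japan 72 (2020).
\bibitem[KT]{KT} E. Kalfagianni and A. T. Tran, \emph{Knot cabling and the degree of the colored Jones polynomial}, arXiv:1501.01574.
\bibitem[KM]{KM} P. B. Kronheimer and T. S. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. IH\'ES 113 (2011).
\bibitem[Mu]{Mu} H. Murakami, \emph{An introduction to the volume conjecture}, arXiv:1002.0126.
\bibitem[MM]{MM} H. Murakami and J. Murakami, \emph{The colored Jones polynomials and the simplicial volume of a knot}, Acta Math. 186 (2001).
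\bibitem[Sa]{Sa} C. Sabbah, \emph{Proximit\'e \'evanescente I}, Compositio Math. 62 (1987).
\bibitem[Ti]{Ti} S. Tillmann, \emph{Normal surfaces in topologically finite 3-manifolds}, Enseign. Math. 54 (2008).
\bibitem[We]{We} J. Weeks, \emph{Computation of hyperbolic structures in knot theory}, Handbook of Knot Theory, Elsevier, 2005; arXiv:math/0309407.
\end{thebibliography}
\end{document}
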